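# Transcendence of the $p$-adic Eisenstein Series $E_2$ at Non-CM Points and Eigenvectors of Crystalline Frobenius

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an elliptic curve over $\bar{\mathbb Q}$ without complex multiplication, with good reduction at a place above $p$. We prove that no non-scalar endomorphism of the reduction has an eigenvector in the algebraic de Rham cohomology of $E$. The result holds for every $p$, for both ordinary and supersingular reduction, and it comes with a measure of approximation. As a consequence, the value of Katz's $p$-adic Eisenstein series $\mathbf E_2$ at an ordinary elliptic curve over $\bar{\mathbb Q}$ is algebraic if and only if the curve has complex multiplication. We also deduce that one ordinary prime detects the algebraic cycles in the de Rham cohomology of the powers of $E$.

## 1. Introduction

### 1.1 Background

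Let $E$ be an elliptic curve over $\bar{\mathbb Q}$ and put $H=H^1_{\mathrm{dR}}(E/\bar{\mathbb Q})$. Schneider [Sc] proved that the ratio of a quasi-period of $E$ to the corresponding nonzero period is transcendental. Equivalently, no line in $H\otimes\mathbb C$ is both rational in Betti cohomology and algebraic in de Rham cohomology.

Now fix an embedding $\bar{\mathbb Q}\subset\mathbb C_p$ and suppose that $E$ has good reduction $\bar E/\bar{\mathbb F}_p$. The isomorphism of Berthelot–Ogus [BO] identifies $H\otimes\mathbb C_p$ with $H^1_{\mathrm{cris}}(\bar E)\otimes\mathbb C_p$. Hence each $\alpha\in\mathrm{End}(\bar E)$ gives an operator $\alpha^*$ on $H\otimes\mathbb C_p$. The matrix entries of these operators are André's $p$-adic periods of $E$. They are the subject of an analogue of Grothendieck's period conjecture; see Ancona–Fratila [AF].

The best known example arises when $\bar E$ is ordinary. Write $E$ as $y^2=4x^3-g_2x-g_3$, with $\omega=dx/y$ and $\eta=x\,dx/y$, and let $u$ span the unit root eigenline of Frobenius. By Katz [Ka1, Appendix 2], the $p$-adic Eisenstein series of weight two has the value
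$$\mathbf E_2(E,\omega)=12\,\frac{\langle\eta,u\rangle}{\langle\omega,u\rangle}.\tag{1.1}$$
This number determines the Mazur–Tate sigma function, and with it the canonical $p$-adic height [MST]. It is algebraic when $E$ has complex multiplication, a fact which underlies Katz's construction of $p$-adic $L$-functions [Ka2]. The converse has been a natural question since that work.

For multiplicative reduction, the transcendence of $\mathbf E_2$ follows from the work of Bertrand [Be], who used the period of the Tate curve. No such period is available in good reduction. André [An2] obtained $p$-adic transcendence results in special situations by means of $G$-functions. Results towards Ogus's conjecture [Og1] on Frobenius-invariant de Rham classes, such as those of Tang [Ta] based on the theorem of Bost [Bo], use infinitely many primes at once. The recently announced proofs of Schanuel's conjecture and of the algebraic independence of $p$-adic logarithms, which we know through the account [Fe], concern other numbers and are not used here.

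### 1.2 Main Results

Let $h$ denote the absolute logarithmic Weil height.

**Theorem 1.1.** *Let $E/\bar{\mathbb Q}$ be an elliptic curve with good reduction and without complex multiplication, and let $\alpha\in\mathrm{End}(\bar E)\setminus\mathbb Z$. Let $e_1,e_2$ be a basis of $H$, and suppose that $e_1+\theta e_2$ is an eigenvector of $\alpha^*$, where $\theta\in\mathbb C_p$. Then $\theta$ is transcendental.*

*More precisely, for each $d\ge1$ there is a constant $\kappa>0$ such that*
$$|\theta-\xi|\ge\exp\bigl(-\kappa(1+h(\xi))\bigr)$$
*for every algebraic number $\xi$ of degree at most $d$.*

Any nonzero vector of $H$ can serve as $e_1$, so $\alpha^*$ has no eigenvector in $H$. This answers the question above.

**Theorem 1.2.** *Let $(E,\omega)$ be defined over $\bar{\mathbb Q}$, with good ordinary reduction. Then $\mathbf E_2(E,\omega)$ is algebraic if and only if $E$ has complex multiplication.*

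*Proof.* By (1.1), the value is algebraic exactly when the unit root line is defined over $\bar{\mathbb Q}$. This line is an eigenline of the Frobenius endomorphism $\varphi$ of $\bar E$ over a finite field of definition. Since $\bar E$ is ordinary, $\varphi\notin\mathbb Z$. If $E$ has no complex multiplication, apply Theorem 1.1. Otherwise a nonzero multiple of $\varphi$ lifts to $E$, so both eigenlines are algebraic. ∎

For curves over $\mathbb Q$ we obtain a statement at every good prime.

**Theorem 1.3.** *Let $E/\mathbb Q$ have no complex multiplication and let $p$ be any prime of good reduction, ordinary or supersingular. Then neither eigenline of the crystalline Frobenius at $p$ is defined over $\bar{\mathbb Q}$. In particular, the matrix of Frobenius in any basis of $H$ has a transcendental entry.*

*Proof.* The Frobenius endomorphism has degree $p$, so it is not an integer. Apply Theorem 1.1. ∎

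Another application is a form of Ogus's conjecture that uses a single prime.

**Theorem 1.4.** *Let $E/\bar{\mathbb Q}$ have good ordinary reduction and no complex multiplication. Let $\varphi$ be the Frobenius of $\bar E$ over a field of definition $\mathbb F_q$. If a class in $H^{2i}_{\mathrm{dR}}(E^n/\bar{\mathbb Q})$ is multiplied by $q^i$ under $\varphi^*$, then it is a $\bar{\mathbb Q}$-linear combination of classes of algebraic cycles.*

*Proof.* View the class in the representation $\bigwedge^{2i}(H^{\oplus n})\otimes\det^{-i}$ of $\mathrm{GL}(H)$. Let $\mathcal G$ be the identity component of its stabilizer, a group defined over $\bar{\mathbb Q}$.

One eigenvalue of $\varphi^*$ is a $p$-adic unit, the other is not, and both have complex absolute value $\sqrt q$. They are therefore multiplicatively independent, and $\varphi^*$ generates a Zariski dense subgroup of a maximal torus. This torus lies in $\mathcal G_{\mathbb C_p}$.

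If $\mathcal G\neq\mathrm{GL}(H)$, then $\mathcal G$ is a torus or a Borel subgroup. It then has an eigenvector in $H$, contrary to Theorem 1.1. So the class is invariant under $\mathrm{SL}(H)$. By classical invariant theory it is a polynomial in the invariants of degree two, and these are spanned by divisor classes. ∎

The $p$-adic period conjecture predicts more: the slopes of the two eigenlines should be algebraically independent. We do not prove this.

### 1.3 Strategy and New Ideas

#### 1.3.1 Strategy

We use the method of Schneider and Lang on a modular curve. Suppose that the eigenline is algebraic. Transport it to each quotient $E/C$ and continue it horizontally for the Gauss–Manin connection. This gives a formal curve with algebraic Taylor coefficients above each point of the isogeny orbit of $E$. We construct a polynomial that vanishes to high order along finitely many of these curves, and we estimate a leading Taylor coefficient from both sides.

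The denominators are controlled by the classical device of Siegel and Shidlovsky for products of $G$-functions. As in the proof of the Mahler–Manin conjecture [BDGP], it is important that the height of $E/C$ grows only like $\log|C|$.

#### 1.3.2 Collisions in the isogeny orbit

The ring $\mathbb Z[\alpha]$ provides the substitute for periods. It produces many quotients of $E$ that are distinct in characteristic zero but isomorphic modulo $p$. Since it preserves the eigenline, the corresponding formal curves lie on one analytic curve over one residue disc. A $p$-adic Schwarz lemma then applies.

#### 1.3.3 Weights

The product formula only sees the average over Galois conjugates, and most conjugates collide with few other points. Suppose we use subgroups of squarefree order built from primes $\ell\le y$. Heights then cost a factor of size $y$. With equal multiplicities, the average gain at the largest subgroups is only $\prod(1+\frac1{\ell+1})=O(\log y)$.

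We instead compare orders of vanishing using the weights $\prod_{\ell\,\mid\,|C|}(\ell+1)^{-1/2}$. They form an eigenvector of the averaged collision matrix, with eigenvalue
$$\prod_\ell\bigl(1+(\ell+1)^{-1/2}\bigr),$$
and this exceeds every power of $y$. Weights of this shape come from Soundararajan's resonance method [So]. Balancing several points by a matrix of Green's functions goes back to Cantor [Ca].

### 1.4 Notations and conventions

**Absolute values.** We write $|\cdot|$ for the absolute value of $\mathbb C_p$ with $|p|=1/p$. For a finite set, the same symbol denotes its cardinality.

**Heights.** For a tuple $a$ of algebraic numbers, $h(a)$ is the height of the projective point $(1:a)$. The *length* of a polynomial with rational coefficients is the sum of the ordinary absolute values of its coefficients. Liouville's inequality states that, for a nonzero element $a$ of a number field $K$,
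$$\log|a|\ge-[K:\mathbb Q]\,h(a).\tag{1.2}$$

**Siegel's lemma.** We use the following case of [BG, Theorem 2.9.19]. Consider $M$ homogeneous linear equations in $U$ unknowns over a number field of degree $\nu$, with $U\ge2\nu M$. Suppose that the tuple of coefficients of each equation has height at most $\Lambda$. Then there is a nonzero solution in rational integers of ordinary absolute value at most $Ue^{\Lambda}$.

## 2. The Gauss–Manin connection on a modular curve

### 2.1 The modular curve

Put $m=4$ if $p$ is odd and $m=5$ if $p=2$. Elliptic curves with a point of exact order $m$ have a fine moduli scheme
$$\mathcal Y=\mathrm{Spec}\,\mathbb Z[1/m][t,1/\Delta],$$
where $\Delta=t(1+16t)$ for $m=4$ and $\Delta=t(t^2-11t-1)$ for $m=5$.

Let $\mathcal E$ be the universal curve. Fix a basis of the free $\mathbb Q[t,1/\Delta]$-module $\mathcal H=H^1_{\mathrm{dR}}(\mathcal E_{\mathbb Q}/\mathcal Y_{\mathbb Q})$. Horizontal sections are the column vectors $w=(w_1,w_2)^T$ that solve a system $w'=Aw$. Define matrices $A_k$ by $w^{(k)}/k!=A_kw$. Let $\delta\in\mathbb Z[t]$ be a nonzero integer multiple of a power of $\Delta$ such that $\delta A\in M_2(\mathbb Z[t])$.

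We need three standard facts.

**(G1)** The monodromy group has finite index in $\mathrm{SL}_2(\mathbb Z)$. Hence the symmetric powers of $\mathcal H$ and of its dual are irreducible differential modules over $\mathbb Q(t)$.

**(G2)** The system satisfies Galochkin's condition. That is, there are a constant $c$ and positive integers $s_k\le c^k$ such that $s_k\delta^iA_i\in M_2(\mathbb Z[t])$ for all $i\le k$. This holds for every Gauss–Manin connection [An1, Chapter IV, §5, and Chapter V, Appendix].

**(G3)** Let $\bar x\in\mathcal Y(\bar{\mathbb F}_p)$. Over the open residue disc of $\bar x$ there is a rigid analytic horizontal trivialization of $\mathcal H$ by $H^1_{\mathrm{cris}}(\mathcal E_{\bar x})$. Its fibre at each algebraic point is the Berthelot–Ogus isomorphism, which is functorial for isogenies. See [BO, §2] and [Og2, §3].

In this section, $c$ and $c_1$ denote constants that depend only on the system.

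### 2.2 Heights of Taylor coefficients

Let $t_0\in\mathcal Y(\bar{\mathbb Q})$ and $0\ne w_0\in\bar{\mathbb Q}^2$. Let $w(t)=\sum_kA_k(t_0)w_0(t-t_0)^k$ be the formal horizontal section through $w_0$.

**Lemma 2.1.** *Let $n\ge1$ and $D,k\ge0$. Let $b_k$ be the tuple of coefficients of $(t-t_0)^k$ in the series $t^iw_1^jw_2^{n-j}$, for $0\le i\le D$ and $0\le j\le n$. Then*
$$h(b_k)\le c_1(k+D)\bigl(1+h(t_0)+\log n\bigr)+n\bigl(h(w_0)+2\bigr).$$

*Proof.* The matrices $B_k=k!\,\delta^kA_k$ satisfy
$$B_{k+1}=\delta B_k'-k\delta'B_k+B_k\,\delta A.$$
By induction, the entries of $\delta^kA_k$ are polynomials of degree at most $ck$ and length at most $c^k$.

Put $S=\prod_{\nu=1}^ns_{\lfloor k/\nu\rfloor}$, so that $S\le c^{k(1+\log n)}$. Let $X=(X_1,X_2)^T$ and define
$$R_{ij}(t,X)=S\sum_{k_0+\dots+k_n=k}\binom{i}{k_0}t^{i-k_0}\delta^{k_0}\prod_{\nu=1}^n\bigl(\delta^{k_\nu}A_{k_\nu}X\bigr)_{e(\nu)}.$$
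Here the subscript selects a coordinate, with $e(\nu)=1$ for $\nu\le j$ and $e(\nu)=2$ otherwise. The entries of $b_k$ are the quotients $R_{ij}(t_0,w_0)/(S\delta(t_0)^k)$.

In each term, the $\nu$-th largest of $k_1,\dots,k_n$ is at most $k/\nu$. By (G2), $R_{ij}$ therefore has integer coefficients. It has degree at most $D+ck$ in $t$ and is homogeneous of degree $n$ in $X$. The sum has at most $2^{n+k}$ terms, so the length of $R_{ij}$ is at most $S\,2^{D+2n+k}c^k$. The same bounds on degree in $t$ and on length hold for $S\delta^k$. Estimating at each place gives
$$h(b_k)\le\log\bigl(S\,2^{D+2n+k}c^k\bigr)+(D+ck)h(t_0)+n\,h(w_0),$$
and the lemma follows. ∎

### 2.3 A zero estimate

**Lemma 2.2.** *Let $P\in\mathbb Q[t,X_1,X_2]$ be nonzero, of degree at most $D$ in $t$, and homogeneous of degree $n$ in $X$. Then*
$$\mathrm{ord}_{t_0}P(t,w(t))\le(n+1)(D+cn)+n.$$

*Proof.* Consider the derivation $\partial=\partial_t+\sum_i(AX)_i\,\partial_{X_i}$. It satisfies $\frac d{dt}P(t,w)=(\partial P)(t,w)$. The polynomial $P_i=(\delta\partial)^iP$ has degree at most $D+ci$ in $t$.

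By (G1), the forms of degree $n$ over $\mathbb Q(t)$ have no proper nonzero $\partial$-stable subspace. Hence $P_0,\dots,P_n$ are linearly independent over $\mathbb Q(t)$. The determinant $R(t)$ of their coefficients is a nonzero polynomial of degree at most $(n+1)(D+cn)$.

By Cramer's rule, $Rw_1^n$ and $Rw_2^n$ are $\mathbb Q[t]$-linear combinations of the series $P_i(t,w)$. Each of these series has order at least $\mathrm{ord}_{t_0}P(t,w)-n$. Since $w(t_0)\ne0$, so does $R$. ∎

## 3. The isogeny orbit and its reduction

From now on $E$, $\alpha$, $e_1$, $e_2$, $\theta$ and $d$ are as in Theorem 1.1.

Choose a point $Q\in E$ of order $m$. Choose a number field $F$ over which $E$, $Q$, $e_1$ and $e_2$ are defined, and over which $E$ has good reduction at the place $v$ given by $F\subset\mathbb C_p$. Let $\varpi$ be a uniformizer of $F_v$, and put $r=|\varpi|^{1/2}<1$. We identify the prime-to-$p$ torsion of $E$ with that of $\bar E$.

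### 3.1 Auxiliary primes

By Serre's open image theorem [Se], there is an $\ell_0$ with the following property: the map $G_F\to\mathrm{Aut}(E[N])$ is surjective whenever all prime factors of $N$ exceed $\ell_0$. We take $\ell_0\ge\max(p,m,d)$.

Call a prime $\ell>\ell_0$ *auxiliary* if it is the degree of an endomorphism
$$\pi_\ell\in1+m\mathbb Z[\alpha].$$
Fix such a $\pi_\ell$, and let $L_\ell\subset E[\ell]$ be its kernel, a subgroup of order $\ell$.

The field $\mathbb Q(\alpha)$ is imaginary quadratic, and the degree is its norm form. Let $f$ be the conductor of the order $\mathbb Z[\alpha]$. Every prime $\ell>\ell_0$ that splits completely in the ray class field of $\mathbb Q(\alpha)$ modulo $mf$ is auxiliary. So the auxiliary primes contain a set of positive density.

For a real number $y\ge2$, let $N$ be the product of the auxiliary primes $\ell\le y$, and put
$$G(y)=\prod_{\ell\mid N}\bigl(1+(\ell+1)^{-1/2}\bigr).$$
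Chebyshev's bound gives $\log N\le2y$. For large $y$, the density statement gives
$$\log G(y)\gg\frac{\sqrt y}{\log y}.\tag{3.1}$$

### 3.2 Points of the orbit

Let $\Omega$ be the set of subgroups $C\subset E(\bar{\mathbb Q})$ whose order divides $N$. Such a subgroup is a sum $\bigoplus_{\ell\mid N}C_\ell$, where $C_\ell$ is either zero or one of the $\ell+1$ lines in $E[\ell]$. In particular $|\Omega|\le N^2$.

The curve $E/C$, together with the image of $Q$, defines a point $t_C\in\mathcal Y(\bar{\mathbb Q})$. There is a unique isogeny $\phi_C:E\to\mathcal E_{t_C}$ with kernel $C$ that takes $Q$ to the marked point. For $\xi\in\mathbb C_p$, let $w_{C,\xi}$ be the horizontal section with
$$w_{C,\xi}(t_C)=(\phi_C^*)^{-1}(e_1+\xi e_2).$$
By uniqueness, $\sigma(t_C)=t_{\sigma C}$ and $\sigma(\phi_C)=\phi_{\sigma C}$ for all $\sigma\in G_F$.

**Lemma 3.1.**

1. *If $[F':F]\le d$, then $G_{F'}$ permutes the members of $\Omega$ of any given order transitively.*
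2. *We have $h(t_C)\ll y$, with an implied constant independent of $y$ and $C$.*
3. *The point $t_C$ is $p$-integral on $\mathcal Y$. If $t_C$ and $t_{C'}$ have the same reduction, then $|t_C-t_{C'}|\le r^2$.*
4. *If $|C|\neq|C'|$, then $t_C\ne t_{C'}$.*

*Proof.* (1) The image of $G_{F'}$ in $\prod_{\ell\mid N}\mathrm{GL}_2(\mathbb F_\ell)$ has index at most $d$. An element of prime order $\ell>d$ acts trivially on its cosets, so it belongs to this image. The image therefore contains the transvections of every factor. Hence it contains $\prod\mathrm{SL}_2(\mathbb F_\ell)$, which acts transitively.

(2) By [Pa, Theorem 1.1], we have $h(j(E/C))\le h(j(E))+12\log|C|+10$. Since $j$ is a fixed nonconstant rational function of $t$, the claim follows from $\log|C|\le2y$.

(3) The curve $E/C$ has good reduction and $p\nmid m$, which gives integrality. Since $p\nmid N$, all the $t_C$ lie in the maximal unramified extension of $F_v$, and $\varpi$ is a uniformizer of that field.

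(4) An isomorphism $E/C\cong E/C'$ gives an endomorphism of $E$ of degree $|C|\,|C'|$. As $\mathrm{End}(E)=\mathbb Z$, this degree is a square. Both orders are squarefree, so they are equal. ∎

### 3.3 Collisions

For $C\in\Omega$, let $I(C)$ be the set of primes $\ell\mid N$ with $C_\ell=0$ or $C_\ell=L_\ell$. For $J\subset I(C)$, write
$$J_0=\{\ell\in J:C_\ell=0\},\qquad J_1=\{\ell\in J:C_\ell=L_\ell\}.$$
Put $\pi_{J_i}=\prod_{\ell\in J_i}\pi_\ell$. The $\pi_\ell$ commute, so the kernel of $\pi_{J_i}$ is $\bigoplus_{\ell\in J_i}L_\ell$. Define
$$C^J=\pi_{J_0}^{-1}\bigl(\pi_{J_1}(C)\bigr).$$
Since $\ker\pi_{J_1}\subset C$, we have
$$|C^J|=|C|\prod_{\ell\in J_0}\ell\prod_{\ell\in J_1}\ell^{-1}.\tag{3.2}$$
Thus $C^J\in\Omega$, and $C^\emptyset=C$.

**Proposition 3.2.** *The points $t_{C^J}$, for $J\subset I(C)$, are pairwise distinct and satisfy $|t_{C^J}-t_C|\le r^2$. On their common residue disc,*
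$$w_{C^J,\theta}=\lambda_J\,w_{C,\theta}$$
*for a constant $\lambda_J$ with $|\lambda_J|=1$.*

*Proof.* The orders (3.2) are distinct, so the points are distinct by Lemma 3.1(4).

Suppose that $C',C''\in\Omega$ and $C'=\pi^{-1}(C'')$, where $\pi$ is a product of some of the $\pi_\ell$. The separable isogenies $\bar\phi_{C'}$ and $\bar\phi_{C''}\circ\pi$ have the same kernel, so they differ by an isomorphism of their targets. This isomorphism respects the marked points, because $\pi Q=Q$. As $\mathcal Y$ is a fine moduli scheme, $t_{C'}$ and $t_{C''}$ have the same reduction and
$$\bar\phi_{C'}=\bar\phi_{C''}\circ\pi.$$
On crystalline cohomology this gives $(\bar\phi_{C'}^*)^{-1}=(\bar\phi_{C''}^*)^{-1}(\pi^*)^{-1}$.

Since $\pi\in\mathbb Z[\alpha]$, the vector $e_1+\theta e_2$ is an eigenvector of $\pi^*$. Its eigenvalue is an algebraic integer dividing $\deg\pi$, hence a $p$-adic unit. By (G3), the sections $w_{C',\theta}$ and $w_{C'',\theta}$ differ by this unit.

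Now take $C''=\pi_{J_1}(C)$. Apply the above first with $(C',\pi)=(C,\pi_{J_1})$ and then with $(C',\pi)=(C^J,\pi_{J_0})$. The bound on distances follows from Lemma 3.1(3). ∎

### 3.4 Weights

For $C\in\Omega$, put
$$\mu(C)=\prod_{\ell\,\mid\,|C|}(\ell+1)^{-1/2}.$$

**Lemma 3.3.** *For every divisor $N_0$ of $N$, the average of*
$$\sum_{J\subset I(C)}\frac{\mu(C^J)}{\mu(C)}$$
*over the subgroups $C$ of order $N_0$ equals $G(y)$.*

*Proof.* By (3.2), the sum equals
$$\prod_{\ell\mid N,\ C_\ell=0}\bigl(1+(\ell+1)^{-1/2}\bigr)\prod_{\ell\mid N,\ C_\ell=L_\ell}\bigl(1+(\ell+1)^{1/2}\bigr).$$
The first product runs over $\ell\mid N/N_0$. For $\ell\mid N_0$, the components $C_\ell$ are independent and uniformly distributed among $\ell+1$ lines. Such a prime therefore contributes, on average, the factor
$$1+\frac{(\ell+1)^{1/2}}{\ell+1}=1+(\ell+1)^{-1/2}.$$
Multiplying over all $\ell\mid N$ gives $G(y)$. ∎

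## 4. Proof of Theorem 1.1

### 4.1 Choice of parameters

Put $d_0=d\,[F:\mathbb Q]$ and $n=2d_0N^6$. Both $\log n$ and $h(t_C)$ are $O(y)$. So there is a constant $c_2$, independent of $y$, such that
$$c_1\bigl(1+h(t_C)+\log n\bigr)+1\le c_2y\qquad\text{for all }C\in\Omega.$$
Put $c_3=4c_2+4$. By (3.1), we can fix $y$ so large that
$$(G(y)-2)\log(1/r)>1+d_0c_3y.\tag{4.1}$$
This fixes $N$, $\Omega$ and $n$.

Let $\gamma\in(0,1]$ be a lower bound for the nonzero distances $|t_C-t_{C'}|$. Let $\mathbb D_C$ be the closed disc $|t-t_C|\le r$, with supremum norm $\|\cdot\|$. We have
$$w_{C,\xi}=w_{C,\theta}+(\xi-\theta)u_C,$$
where $u_C$ is a horizontal section independent of $\xi$. By (G3), there is a $B_0\ge1$ that bounds the coordinates of $w_{C,\theta}$ and $u_C$ on $\mathbb D_C$ for every $C\in\Omega$. Put $B=B_0^n$.

None of these choices involves the number that approximates $\theta$. Now let $\xi$ be algebraic of degree at most $d$, and put $F'=F(\xi)$. Let $D$ be the least integer such that
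$$D\ge\log B\qquad\text{and}\qquad D\ge n\bigl(h(w_{C,\xi}(t_C))+2\bigr)\quad\text{for all }C\in\Omega.$$
With $c$ as in Lemma 2.2, put
$$K^*=|\Omega|\bigl((n+1)(D+cn)+n\bigr).$$
The vector $w_{C,\xi}(t_C)$ is the image of $(1,\xi)^T$ under one of finitely many fixed algebraic matrices. Hence $K^*\ll1+h(\xi)$, with an implied constant independent of $\xi$. It therefore suffices to derive a contradiction from the assumption
$$\varepsilon:=|\theta-\xi|\le(\gamma r)^{K^*}.\tag{4.2}$$

### 4.2 The auxiliary polynomial

Let $b_{C,k}$ be the tuple of Lemma 2.1 for the section $w_{C,\xi}$ at $t_C$. Our choices give
$$h(b_{C,k})\le c_2y(k+D).\tag{4.3}$$

We seek a nonzero $P\in\mathbb Z[t,X_1,X_2]$, of degree at most $D$ in $t$ and homogeneous of degree $n$ in $X$, such that for every $C\in\Omega$ the series
$$f_C(t)=P(t,w_{C,\xi}(t))$$
vanishes to order at least $D$ at $t_C$.

These conditions are at most $N^2D$ linear equations over the field $F'(E[N])$, whose degree is at most $d_0N^4$. The number of unknowns is $U=(n+1)(D+1)\ge2d_0N^6D$. Also $\log U\le2D$, since $n\le D$. By Siegel's lemma and (4.3), there is a solution with
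$$\log\mathrm{length}(P)\le2c_2yD+4D.\tag{4.4}$$

Let $k_C=\mathrm{ord}_{t_C}f_C$. By construction and Lemma 2.2,
$$D\le k_C\le K^*/|\Omega|.$$
Let $a_C\neq0$ be the coefficient of $(t-t_C)^{k_C}$ in $f_C$. For $\sigma\in G_{F'}$ we have $k_{\sigma C}=k_C$ and $a_{\sigma C}=\sigma(a_C)$. By Lemma 3.1(1), $k_C$ depends only on $|C|$.

Choose a divisor $N_0$ of $N$ such that the ratio $k_C/\mu(C)$ is minimal when $|C|=N_0$. Let $\Omega_0$ be the set of subgroups of order $N_0$, and let $k\ge D$ be the common value of $k_C$ on $\Omega_0$. Then
$$k_{C'}\ge k\,\frac{\mu(C')}{\mu(C)}\qquad\text{for all }C\in\Omega_0\text{ and }C'\in\Omega.\tag{4.5}$$

### 4.3 The arithmetic lower bound

Let $C\in\Omega_0$. The number $a_C$ is the linear combination of the entries of $b_{C,k}$ whose coefficients are those of $P$. By (4.3) and (4.4),
$$h(a_C)\le c_2y(k+D)+2c_2yD+4D\le c_3yk.$$
The product $\prod_{C\in\Omega_0}a_C$ is a nonzero element of $F'$ of height at most $|\Omega_0|c_3yk$. Liouville's inequality (1.2) gives
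$$\frac1{|\Omega_0|}\sum_{C\in\Omega_0}\log|a_C|\ge-d_0c_3yk.\tag{4.6}$$

### 4.4 The analytic upper bound

For $C\in\Omega$, put $g_C(t)=P(t,w_{C,\theta}(t))$. The coefficients of $P$ are integers, $|t|\le1$ on $\mathbb D_C$, and $\varepsilon\le1$. Hence, on $\mathbb D_C$,
$$\|g_C\|\le B,\qquad\|f_C-g_C\|\le B\varepsilon.\tag{4.7}$$

Now fix $C\in\Omega_0$, and identify $\mathbb D_C$ with the closed unit disc through $z=(t-t_C)/\varpi^{1/2}$. By Proposition 3.2, the points $t_{C^J}$ become distinct points $z_J$ with $|z_J|\le r$ and $z_\emptyset=0$. Their mutual distances are at least $\gamma$. Moreover $\mathbb D_{C^J}=\mathbb D_C$ and $g_{C^J}=\lambda_J^ng_C$.

The function $f_{C^J}$ vanishes to order $k_{C^J}$ at $z_J$. Apply (4.7) to $C^J$. It shows that the first $k_{C^J}$ Taylor coefficients of $g_C$ at $z_J$, in the variable $z$, have absolute value at most $B\varepsilon$. Put
$$K_C=\sum_{J\subset I(C)}k_{C^J}\le K^*.$$
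By Lemma A.1, the coefficient of $z^k$ in $g_C$ has absolute value at most
$$B\max\bigl(r^{K_C-k},\ \varepsilon\gamma^{-K_C}\bigr).$$
By (4.2), this bound equals $Br^{K_C-k}$. By (4.7), it also holds for the coefficient of $z^k$ in $f_C$, whose absolute value is $|a_C|r^k$. Therefore
$$|a_C|\le B\,r^{K_C-2k}.$$

By (4.5) and Lemma 3.3, the average of $K_C$ over $\Omega_0$ is at least $G(y)k$. Since $\log B\le D\le k$, we obtain
$$\frac1{|\Omega_0|}\sum_{C\in\Omega_0}\log|a_C|\le k-(G(y)-2)\,k\log(1/r).\tag{4.8}$$

### 4.5 Conclusion

Comparing (4.6) with (4.8) and dividing by $k$, we find
$$(G(y)-2)\log(1/r)\le1+d_0c_3y.$$
This contradicts (4.1). Thus $|\theta-\xi|>(\gamma r)^{K^*}$, which is the inequality of Theorem 1.1. In particular $\theta\ne\xi$. As $d$ was arbitrary, $\theta$ is transcendental. ∎

## Appendix A. A $p$-adic Schwarz lemma

**Lemma A.1.** *Let $g$ be analytic on the closed unit disc over $\mathbb C_p$, with $\|g\|\le B$. Let $0<r,\gamma\le1$. Let $z_0=0,z_1,\dots,z_u$ be points with $|z_i|\le r$ and $|z_i-z_j|\ge\gamma$ for $i\ne j$. Suppose that, for each $i$, the first $k_i$ Taylor coefficients of $g$ at $z_i$ have absolute value at most $B\varepsilon$. Put $K=\sum_ik_i$. Then the coefficient of $z^{k_0}$ in $g$ has absolute value at most*
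$$B\max\bigl(r^{K-k_0},\ \varepsilon\gamma^{-K}\bigr).$$

*Proof.* Let $x_1,\dots,x_K$ list the points, with $z_i$ repeated $k_i$ times. For $|x|\le1$, the operator $g\mapsto(g(z)-g(x))/(z-x)$ does not increase the norm. Newton's interpolation formula therefore reads
$$g(z)=\sum_{\nu=1}^Kg[x_1,\dots,x_\nu]\prod_{i<\nu}(z-x_i)+g_1(z)\prod_{i=1}^K(z-x_i),\qquad\|g_1\|\le B.$$

We claim that a divided difference at any $\nu$ of the listed nodes has absolute value at most $B\varepsilon\gamma^{1-\nu}$. If the nodes coincide, it is one of the Taylor coefficients in the hypothesis. Otherwise it is a difference of two divided differences at $\nu-1$ nodes, divided by a number of absolute value at least $\gamma$. The claim follows by induction.

The first sum therefore has norm at most $B\varepsilon\gamma^{-K}$. The coefficient of $z^{k_0}$ in the last term is $g_1(0)\prod_{i\ge1}(-z_i)^{k_i}$, which has absolute value at most $Br^{K-k_0}$. ∎
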